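\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Riem}{{\rm Riem}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Div}{{\rm Div}\,}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cS}{{\cal S}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Volume estimates for Einstein metrics without a non-collapsing hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M$ be an Einstein manifold and let $E(M)=\int_M|\Riem|^2$ be its energy. Chen and Donaldson \cite{CD1}, \cite{CD2} used the energy to bound the volume of $Z_r$, the $r$-neighbourhood of the set where $|\Riem|\geq r^{-2}$. They worked with K\"ahler-Einstein metrics of bounded diameter in an integral class, and one role of these hypotheses is to bound the volumes of balls from below. A great deal is now known under such a lower bound. Limits are smooth outside codimension four \cite{CN}, the energy is locally bounded \cite{JN}, and in the K\"ahler case the limits are normal complex spaces \cite{DS}, \cite{DL}. None of this applies until one knows that the manifold does not collapse.

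We show here that when the Einstein constant is negative the energy itself prevents collapse, outside a set of small volume. In dimension four this is a theorem of Cheeger and Tian \cite{CT}. We prove it in every dimension, with the same $L^2$ energy, for metrics which need not be K\"ahler and may have any diameter.

Except in Theorems 2 and 3, our standing assumptions are as follows.
\begin{itemize}
\item $(M,g)$ is a complete Riemannian manifold, or effective orbifold, of real dimension $n\geq 2$.
\item $\Ric(g)=-g$.
\item $E(M)$ is finite.
\end{itemize}
The second condition bounds $|\Riem|$ below by a positive constant depending on $n$, so
\begin{equation}\label{eq:vol} \Vol(M)\leq C(n)E(M). \end{equation}
For $\delta>0$ we define the thin part of $M$ to be
$$ T_\delta=\{x\in M: \Vol\, B(x,1)\leq\delta\}. $$
Our main result is an estimate for its volume.

\begin{thm} For every $\epsilon>0$ there is a $\delta=\delta(n,\epsilon)>0$ such that
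$$\Vol(T_\delta)\leq \epsilon\, E(M).$$
\end{thm}

Thus a bound on the ratio $E(M)/\Vol(M)$ implies that all but a small fraction of $M$ is non-collapsed. Together with the non-collapsed theory this gives a volume estimate of the kind considered in \cite{CD2}.

\begin{cor} For every $\epsilon>0$ there is an $r=r(n,\epsilon)>0$ with the following property. If $M$ is a manifold, the points which lie in $Z_r$ or have injectivity radius less than $r$ form a set of volume at most $\epsilon E(M)$.
\end{cor}

Next we have an extension to Einstein metrics of the theorems of Hurwitz and of Kazhdan and Margulis \cite{KM}.

\begin{cor} If $E(M)\leq\Lambda\Vol(M)$ then $M$ contains a unit ball of volume at least $v=v(n,\Lambda)>0$. If $M$ is also a closed manifold then its isometry group has order at most $\Vol(M)/v$.
\end{cor}

We also get a compactness theorem in which no volume is lost. For $n=4$ this comes from the work of Anderson \cite{A} and from \cite{CT}.

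\begin{cor} Let $M_i$ be closed $n$-manifolds with $\Ric=-g$ and bounded energy, and suppose that $\Vol(M_i)\to V_\infty>0$. After passing to a subsequence there are finitely or countably many sequences of base points $p_i^k\in M_i$, with mutual distances tending to infinity, such that
\begin{itemize}
\item $(M_i,p_i^k)$ has a non-collapsed based Gromov-Hausdorff limit $M^k_\infty$, which is a smooth Einstein manifold outside a closed set of codimension at least four;
\item $\sum_k\Vol(M^k_\infty)=V_\infty$.
\end{itemize}
\end{cor}

Theorem 1 will follow from an inequality which holds for all metrics. Write $\Ric_{\max}$ for the largest eigenvalue of the Ricci tensor at a point.

\begin{thm} For every $\epsilon>0$ there is a $\delta=\delta(n,\epsilon)>0$ such that, on any complete Riemannian manifold or effective orbifold of dimension $n$,
$$ \Vol(T_\delta)\leq\int_M(1+\Ric_{\max})_+ +\epsilon\int_M\left(1+|\Riem|^2+|\nabla\Riem|\right). $$
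\end{thm}

Theorem 2 is proved on the frame bundle, using a general statement about collapse under integral bounds. Fix a Euclidean space $V$ of dimension $N$. By a {\it framed manifold} we mean a complete Riemannian manifold $F$ of finite volume with a linear map $X\mapsto X^*$ from $V$ to the volume-preserving vector fields on $F$, which gives an isometry $V\to T_uF$ at each point $u$. We write $\mu$ for the volume measure scaled to have mass one. The structure function
$$c:F\to\cC={\rm Hom}(\Lambda^2V,V)$$
is defined by $[X^*,Z^*]=(c(X,Z))^*$. For any $c\in\cC$ we write $[X,Z]_c=c(X,Z)$, and we use a Euclidean norm on $\cC$ with $|[X,Z]_c|\leq|c||X||Z|$. A subset of $V$ is {\it abelian for $c$} if this bracket vanishes on it.

For $Z\in V$ let $\alpha_Z$ be the endomorphism $X\mapsto[X,Z]_c$. Let $\Gr$ be the union of the Grassmannians of non-zero subspaces of $V$. For a smooth map $f:\Gr\to V$, with components $f_j$ in an orthonormal basis $Z_j$, put
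$$ \Div f(c,\fg)=\sum_j\frac{d}{dt}\Big|_{t=0}f_j\big(\exp(t\alpha_{Z_j})\fg\big). $$
If $\fg(u)$ is spanned by local infinitesimal symmetries of the framing, this is the divergence of the vector field $f(\fg(u))^*$ on $F$.

\begin{thm} Let $\cC_0\subset\cC$ be closed, and let $h$ be a continuous function on $\cC_0$ with $0\leq h\leq C(1+|c|^2)$. Suppose that there is a smooth map $f:\Gr\to V$ such that
\begin{equation}\label{eq:hyp} \Div f(c,\fg)\geq(1-h(c))\dim\fg \end{equation}
whenever $c\in\cC_0$ and $\fg$ is abelian for $c$. Let $F_i$ be framed manifolds with structure functions taking values in $\cC_0$ and with $\int(|c|^2+|dc|)\,d\mu_i\leq\Lambda$. Let $\delta_i\to0$ and put $T_i=\{u\in F_i:\Vol\,B(u,1)\leq\delta_i\}$. Then
$$ \limsup_{i\to\infty}\Big(\mu_i(T_i)-\int_{F_i}h(c)\,d\mu_i\Big)\leq0. $$
\end{thm}

The principle behind these results is that collapse produces local Killing fields, while negative Ricci curvature forbids them. For bounded curvature the first half is the theory of Cheeger, Fukaya and Gromov \cite{CFG}. The use of short loops and their holonomy comes from Gromov \cite{Gr} and Buser and Karcher \cite{BK}, and that of the frame bundle from Fukaya \cite{F}. The second half is Bochner's theorem, which Rong \cite{R} extended to invariant $F$-structures. The vector field in Section 3 is a regularised form of the gradient of the logarithm of the orbit volume, which is the usual tool in such arguments. For locally symmetric spaces, Theorem 1 corresponds to Gelander's form of the Kazhdan-Margulis theorem \cite{Ge}. For K\"ahler-Einstein metrics of bounded volume, compactness has been obtained from algebraic geometry by Song, Sturm and Wang \cite{SSW}.

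The proof in \cite{CT} reduces to bounded curvature by an $\epsilon$-regularity theorem and then uses the Chern-Gauss-Bonnet formula. Both steps are special to low dimensions. From dimension six onwards small energy gives no pointwise control of the curvature. The singularities $\bC^q/\Gamma$ with $q\geq3$, which are excluded in \cite{CD2} by the integrality condition, can form with arbitrarily little energy. So our argument does not look for a region of bounded curvature. It finds the symmetries by counting the returns of the flows $X^*$, and estimates every error term using the fact that these flows preserve volume.

\section{Theorem 2 implies Theorem 1}

When $\Ric=-g$ the first integral in Theorem 2 vanishes. In view of (\ref{eq:vol}) it is enough to show that
\begin{equation}\label{eq:grad} \int_M|\nabla\Riem|\leq C(n)E(M). \end{equation}
This follows from the refined Kato inequality of Bando, Kasue and Nakajima \cite{BKN}, which we recall. Regard $\Riem$ as a $2$-form with values in $\Lambda^2$. It is closed and, since the metric is Einstein, co-closed. So at each point $\nabla\Riem$ lies in the kernel of both the wedge product and the contraction on $T^*\otimes\Lambda^2\otimes\Lambda^2$. This kernel contains no non-zero tensor $\theta\otimes S$, because $|\theta\wedge S|^2+|\iota_\theta S|^2=|\theta|^2|S|^2$. By compactness it makes a definite angle with all such tensors. Hence the smooth positive function $q=|\Riem|$ satisfies $|\nabla q|^2\leq(1-\beta)|\nabla\Riem|^2$ for some $\beta=\beta(n)>0$.

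We have $|\Delta\Riem|\leq Cq^2$, since $q$ is bounded below. Therefore
$$ \Delta q\geq\beta\,q^{-1}|\nabla\Riem|^2-Cq^2. $$
Multiply by $\chi^2$, where $\chi$ has compact support, $0\leq\chi\leq1$ and $|\nabla\chi|\leq1$. Integrating, we get
$$ \beta\int\chi^2\frac{|\nabla\Riem|^2}{q}\leq CE(M)+2\int\chi|\nabla\Riem|\leq CE(M)+\frac\beta2\int\chi^2\frac{|\nabla\Riem|^2}{q}+\frac2\beta\int q. $$
Letting $\chi$ increase to $1$ gives $\int q^{-1}|\nabla\Riem|^2\leq CE(M)$. Since $|\nabla\Riem|\leq q+q^{-1}|\nabla\Riem|^2$, this proves (\ref{eq:grad}) and hence Theorem 1.

\

We now deduce the corollaries. For Corollary 1, choose $\delta$ so that $\Vol(T_\delta)\leq\epsilon E(M)/2$. By Bishop-Gromov comparison, $M\setminus T_\delta$ is covered by at most $C\Vol(M)/\delta$ unit balls centred outside $T_\delta$. Cheeger and Naber \cite{CN} show that a unit ball of volume at least $\delta$ in an Einstein manifold with $|\Ric|\leq n-1$ meets $Z_r$ in a set of volume at most $C(n,\delta)r^3$. By (\ref{eq:vol}) we can therefore fix $r$ so that $\Vol(Z_r\cup T_\delta)\leq\epsilon E(M)$. Outside $Z_r\cup T_\delta$ the injectivity radius is bounded below in terms of $n,\delta,r$, by \cite{CGT}. We finish by making $r$ smaller.

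For Corollary 2, take $\epsilon=1/(2\Lambda)$, so that $T_\delta\neq M$. The isometry group $G$ of a closed $M$ is finite by Bochner's theorem, and we apply the first statement to the orbifold $M/G$.

For Corollary 3, choose for each integer $j$ a maximal $2$-separated subset of $M_i\setminus T_{1/j}$. It has at most $j\Vol(M_i)$ points, and for large $j$ and $i$ it is non-empty by Theorem 1. Pass to a diagonal subsequence along which the size of each of these sets is eventually constant and all mutual distances converge in $[0,\infty]$. Take one sequence $p_i^k$ from each class of sequences at bounded distance. We may assume that the based limits exist. They are non-collapsed, so the volumes of balls converge \cite{CC} and the singular sets have codimension at least four \cite{CN}. Balls of a fixed radius about different base points are eventually disjoint, so $\sum\Vol(M^k_\infty)\leq V_\infty$. For each $j$, finitely many such balls cover $M_i\setminus T_{1/j}$, so Theorem 1 gives the opposite inequality.

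\section{Theorem 3 implies Theorem 2}

Let $V=\bR^n\oplus\mathfrak{so}(n)$, with the Hilbert-Schmidt norm on the second factor. Let $F$ be the orthonormal frame bundle of $M$, which is a manifold even when $M$ is an orbifold. For $X=(\xi,A)$, let $X^*$ be the sum of the standard horizontal field defined by $\xi$ and the vertical field defined by $A$. The structure equations say that
\begin{equation}\label{eq:bracket} [(\xi,A),(\eta,B)]_c=\big(A\eta-B\xi,\ [A,B]-R(\xi,\eta)\big), \end{equation}
where $R$ is the curvature tensor written in the frame $u$. Our sign convention is $\Ric(\xi,\xi)=\sum_i\langle R(e_i,\xi)\xi,e_i\rangle$. Each $\alpha_Z$ has trace zero, so the fields $X^*$ preserve volume. Thus $F$ is a framed manifold if $M$ has finite volume, and
$$ |c|^2+|dc|\leq C(n)(1+|\Riem|^2+|\nabla\Riem|). $$
Let $\cC_0$ be the set of brackets (\ref{eq:bracket}) with $R$ an algebraic curvature tensor.

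\begin{prop} For each $\lambda>0$ there is a smooth map $f:\Gr\to V$ satisfying (\ref{eq:hyp}) with
$$ h(c)=(1+\Ric_{\max})_++\frac{\lambda^2}{4}(1+2N|c|)^2. $$
\end{prop}

Give $V$ the auxiliary Euclidean norm $|\xi|^2+\lambda^2|A|^2$. Let $X_a=(\xi_a,A_a)$ be a basis of $\fg$, let $G_{ab}$ be its Gram matrix in this norm and let $G^{ab}$ be the inverse matrix. We define
$$ f(\fg)=\Big(-\sum G^{ab}A_a\xi_b,\ 0\Big). $$
This is independent of the basis and is smooth on $\Gr$.

To compute $\Div f$ at an abelian subspace, choose a basis for which $G_{ab}=\delta_{ab}$ and the $\xi_a$ are mutually orthogonal. Put
$$p_a=\lambda^2|A_a|^2=1-|\xi_a|^2.$$
Only the directions $Z=(e_i,0)$ contribute, and for these $\alpha_ZX_a=(A_ae_i,R(e_i,\xi_a))$. Since $\fg$ is abelian we have $A_a\xi_b=A_b\xi_a$. Differentiating $A_a$, $\xi_b$ and $G^{ab}$ in turn gives
\begin{equation}\label{eq:div} \Div f=-\sum_a\Ric(\xi_a,\xi_a)+{\cal Q}+2\lambda^2\sum_{a,b}\langle R(A_a\xi_b,\xi_a),A_b\rangle, \end{equation}
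where
$$ {\cal Q}=\sum_a|A_a|^2-2\sum_{a,b}|A_a\xi_b|^2. $$

We claim that ${\cal Q}\geq\lambda^{-2}\sum p_a^2$. The expression $\langle A_a\xi_b,\xi_d\rangle$ is symmetric in $a,b$ and skew in $b,d$, so it vanishes. Thus each $A_a$ maps the span $W$ of the $\xi_b$ into $W^\perp$. Let $A_a^\perp$ be the component of $A_a$ in $\mathfrak{so}(W^\perp)$. Put $x_{ab}=|A_a\xi_b|^2/|\xi_b|^2$, with $x_{ab}=0$ if $\xi_b=0$. Then
$$ |A_a|^2=|A_a^\perp|^2+2\sum_bx_{ab},\qquad {\cal Q}=\sum_a|A_a^\perp|^2+2\sum_{a,b}p_bx_{ab}. $$
If $p_a\geq p_b$ then $|\xi_a|\leq|\xi_b|$, and the relation $A_a\xi_b=A_b\xi_a$ gives $x_{ab}\leq x_{ba}$. (Both vanish if $\xi_a=0$.) So $(p_a-p_b)(x_{ba}-x_{ab})\geq0$ for all $a,b$, and hence $\sum p_bx_{ab}\geq\sum p_ax_{ab}$. It follows that ${\cal Q}\geq\sum p_a|A_a|^2$, which is the claim.

The last term in (\ref{eq:div}) has modulus at most $2\lambda^2|c|(\sum|A_a|)^2\leq2N|c|\sum p_a$. Also $-\Ric(\xi_a,\xi_a)\geq1-p_a-(1+\Ric_{\max})_+$. Therefore
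$$ \Div f\geq\sum_a\Big(1-(1+\Ric_{\max})_+-(1+2N|c|)p_a+\lambda^{-2}p_a^2\Big), $$
and Proposition 1 follows by minimising over each $p_a$.

\

Suppose now that Theorem 2 fails for some $\epsilon$. Then there are $\delta_i\to0$ and spaces $M_i$ which violate the inequality. These have finite volume, and the average of $1+|\Riem|^2+|\nabla\Riem|$ over $M_i$ is at most $1/\epsilon$. So the frame bundles $F_i$ satisfy the integral bound in Theorem 3, with $\Lambda=C(n)/\epsilon$. A unit ball in $F_i$ projects into a unit ball in $M_i$. Hence the preimage of $T_{\delta_i}$ lies in the set $T_i$ where unit balls have volume at most $C(n)\delta_i$, and
$$ \mu_i(T_i)-\int(1+\Ric_{\max})_+\,d\mu_i\geq\epsilon. $$
By Theorem 3 and Proposition 1, the upper limit of the left hand side is at most $C(n)\lambda^2(1+\Lambda)$. This is a contradiction when $\lambda$ is small.

\section{Proof of Theorem 3: Counting returns}

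We first attach to each point and each small scale $r$ a measure on $V$ which records the returns of the flows, and we compute how this measure varies. Then we show that at a typical point, at the scale where returns first appear, it is close to the counting measure of an abelian lattice. Finally we build a vector field from these measures and integrate its divergence over all scales.

We write $B_R$ for the open ball of radius $R$ about $0$ in $V$. Constants $C$ may depend on $N$, $\Lambda$, $R$ and the test functions in use. They never depend on the framed manifold, the point or the scale.

\subsection*{The return measures}

For $Y\in V$ let $\Phi_Y$ be the time-one flow of $Y^*$. For a function $b\geq 0$ on $F$ put $\overline b(u,Y)=\int_0^1b(\Phi_{sY}u)\,ds$. The flows preserve $\mu$, so for each $Y$
\begin{equation}\label{eq:liouville} \int\overline b(u,Y)\,d\mu(u)=\int b\,d\mu. \end{equation}
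Let $a=(1+|c|^2)^{1/2}$ and $\kappa(u,Y)=|Y|\,\overline a(u,Y)$. We say that $Y$ is {\it tame} at $u$ if $\kappa\leq1/10$. The tame vectors at $u$ form a compact set. Fix a smooth cut-off function with values in $[0,1]$, equal to $1$ on $[0,1/20]$ and to $0$ on $[1/10,\infty)$. Let $w(u,Y)$ be its value at $\kappa(u,Y)$. This is a smooth function of $(u,Y)$.

Suppose that $u$ moves with velocity $Z^*$ and $Y$ with velocity $\dot Y$. Then $\Phi_{sY}u$ moves with velocity $Z(s)^*$, where
$$ \frac{dZ}{ds}=\dot Y-[Y,Z(s)]_{c(\Phi_{sY}u)},\qquad Z(0)=Z. $$
Write $Z(1)=PZ+Q\dot Y$. If $Y$ is tame, solving this equation by iteration gives $|Z(s)|\leq2(|Z|+|\dot Y|)$ and
\begin{equation}\label{eq:PQ} \|P-1\|,\ \|Q-1\|\leq2\kappa,\qquad \|P-1+[Y,\cdot\,]_{c(u)}\|\leq\kappa^2+|Y|^2\,\overline{|dc|}. \end{equation}
In particular, near a tame vector the map $Y\mapsto\Phi_Yu$ is a local diffeomorphism with Jacobian between $2^{-N}$ and $2^N$. So each of its fibres contains finitely many tame vectors, and for fixed $u$ their number is bounded.

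Fix $u\in F$ and a scale $r>0$. A {\it partner} of $X\in V$ is a vector $X'$ such that $rX'$ is tame at $u$ and $\Phi_{rX'}u=\Phi_{rX}u$. We allow $X'=X$. We write $w,\kappa$ and so on for the values at $(u,rX)$, and use primes for the values at $(u,rX')$. The {\it return measure} is the finite measure on $V$ given by
$$ \nu=\nu(u,X,r)=\sum_{X'}w'\,\delta_{X'-X}, $$
where the sum runs over the partners of $X$. The integral $\nu(\varphi)$ of a smooth function $\varphi$ depends smoothly on $(u,X,r)$. We put
$$ \phi(\gamma)=(1+|\gamma|^2)^{-N-2},\qquad\Theta=\nu(\phi). $$
For fixed $u$ we have $w\to1$ and $\Theta\to1$ as $r\to0$, uniformly for $X\in B_1$. Indeed, the partners other than $X$ are bounded in number and tend to infinity.

\begin{lem} Fix $u$, $r$ and $K\geq1$. For any measurable function $b\geq0$ on $V$,
\begin{equation}\label{eq:exchange} \int_{B_R}w\,1_{\{\Theta\leq K\}}\sum_{X'}b(X')\,dX\leq CK\int_Vb. \end{equation}
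Also
\begin{equation}\label{eq:thin} \int_{B_1}w\,1_{\{\Theta\leq K\}}\,dX\leq CKr^{-N}\Vol\,B(u,r). \end{equation}
\end{lem}

Consider the points $X\in B_R$ in one fibre of the map $X\mapsto\Phi_{rX}u$ which have $w>0$ and $\Theta\leq K$. Divide $B_R$ into a bounded number of pieces of diameter at most $1$. The points in one piece are partners of each other, so their weights have sum at most $2^{N+2}K$. Thus the total weight of these points is at most $CK$. Both inequalities now follow from the area formula, since the Jacobian of the map is comparable to $r^N$ wherever $rX$ is tame.

\subsection*{The variation of the return measures}

Let $\cS$ be the space of smooth functions $\varphi$ on $V$ such that $|\nabla^j\varphi|\leq C_j(1+|\gamma|)^{-j}\phi$ for all $j\geq0$. A function of a measure $\nu$ is {\it admissible} if it has the form
$$ \Psi(\nu)=\psi\big(\nu(\phi),\nu(\varphi_1),\dots,\nu(\varphi_J)\big), $$
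where $\varphi_j\in\cS$ and $\psi$ is a smooth function which vanishes when its first argument is large. Admissible functions are bounded. For an endomorphism $\alpha$ of $V$ put
$$ D_\alpha\Psi(\nu)=\frac d{dt}\Big|_{t=0}\Psi\big(\exp(t\alpha)_*\nu\big). $$
This is linear in $\alpha$. It is again admissible, because $\gamma\mapsto d\varphi_\gamma(\alpha\gamma)$ lies in $\cS$ when $\varphi$ does. We write $S$ for $D_\alpha$ with $\alpha=-1$. We also set
$$ \widehat\Psi(u,X,r)=w\,\Psi(\nu(u,X,r)),\qquad\av\Psi(u,r)=\frac1{|B_1|}\int_{B_1}\widehat\Psi\,dX. $$

For $r\leq1$, all errors will be measured by the three functions
$$ \sigma(u,X,r)=r(1+|X|)^2\,\overline{(a^2+|dc|)}(u,rX), $$
$$ \sigma_1(u,r)=\int_V\phi(X)\,\sigma\,dX,\qquad\sigma_2(u,r)=\int_V\phi(X)\,\overline{\sigma_1}\,dX. $$
Here $\overline{\sigma_1}$ means $\overline b(u,rX)$ with $b=\sigma_1(\cdot,r)$. Note that $\kappa\leq\sigma$, that $\kappa^2\leq r\sigma$ and that $1-w\leq20\sigma$. By (\ref{eq:liouville}),
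\begin{equation}\label{eq:small} \int_F(\sigma_1+\sigma_2)\,d\mu\leq Cr. \end{equation}

\begin{lem} Let $\Psi$ be admissible, $|Z|\leq1$ and $r\leq1$, and let $\alpha_Z$ be defined by $c(u)$. Then
$$ \int_{B_R}\Big(|Z^*\widehat\Psi-\widehat{D_{\alpha_Z}\Psi}|+|\nabla_X\widehat\Psi|+|r\partial_r\widehat\Psi-\widehat{S\Psi}|\Big)dX\leq C\sigma_1(u,r). $$
\end{lem}

We use a dot for any one of the three derivatives $Z^*$, $\partial/\partial X_j$ and $r\partial_r$, and we let $\alpha$ be $\alpha_Z$, $0$ and $-1$ respectively. In the last two cases we put $Z=0$. In every case $Y=rX$ satisfies $|\dot Y|\leq Cr$, and in the first $\dot Y=0$. We may assume that $Y$ is tame. Let $X'$ be a partner, and put $Y'=rX'$ and $\gamma=(Y'-Y)/r$. Differentiating the equation $\Phi_Yu=\Phi_{Y'}u$ gives
\begin{equation}\label{eq:partner} \dot Y'-\dot Y=(Q')^{-1}\big((P-P')Z+(Q-Q')\dot Y\big). \end{equation}
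By (\ref{eq:PQ}) the right hand side differs from $[Y'-Y,Z]_{c(u)}$ by at most $Cr(\sigma+\sigma')$. Hence
$$ |\dot\gamma-\alpha\gamma|\leq C(\sigma+\sigma'). $$

Next we consider the weights. We have
$$ |\dot\kappa|\leq|\dot Y|\,\overline a+2|Y|\,\overline{|dc|}\,(|Z|+|\dot Y|), $$
so $|\dot w|\leq C\sigma$. If $\dot w'\neq0$ then $\kappa'\geq1/20\geq\kappa/2$, and (\ref{eq:partner}) gives $|\dot Y'|\leq C(r+\kappa')$. The same formula, applied to $\kappa'$, then gives $|\dot w'|\leq C\sigma'$.

Since $\phi(X'-X)\leq C\phi(X')$ for $X\in B_R$, we conclude that for $\varphi\in\cS$
$$ \big|\,\nu(\varphi)^{\textstyle\cdot}-\nu\big(d\varphi_\gamma(\alpha\gamma)\big)\big|\leq C\sum_{X'}\phi(X'-X)(w'\sigma+\sigma')\leq C\Theta\sigma+C\sum_{X'}\phi(X')\sigma'. $$
Choose $K$ so that $\psi$ vanishes when its first argument exceeds $K$. By the chain rule, the integrand in the lemma is at most
$$ C\sigma+Cw\,1_{\{\Theta\leq K\}}\sum_{X'}\phi(X')\sigma'. $$
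Lemma 2 now follows from (\ref{eq:exchange}).

\

In particular we have
\begin{equation}\label{eq:A} |Z^*\av\Psi-\av{D_{\alpha_Z}\Psi}|\leq C|Z|\sigma_1, \end{equation}
\begin{equation}\label{eq:B} |r\partial_r\av\Psi-\av{S\Psi}|\leq C\sigma_1. \end{equation}
We also need a Taylor expansion. At a fixed scale $r\leq 1$, and for $X\in B_R$,
\begin{equation}\label{eq:C} \big|\av\Psi(\Phi_{rX}u)-\av\Psi(u)-r\av{D_{\alpha_X}\Psi}(u)\big|\leq Cr\,a(u)\,(\sigma+\overline{\sigma_1}). \end{equation}
To prove this we integrate (\ref{eq:A}) along the flow line, and it remains to bound the oscillation of $\av{D_{\alpha_X}\Psi}$ along that line. This function is a finite sum of products of a matrix entry of $\alpha_X$ with a bounded function $\av{\Psi'}$, where $\Psi'$ is admissible. The matrix entries are at most $Ca(u)$ at $u$, and they vary by at most $Cr\overline{|dc|}$. By (\ref{eq:A}) the functions $\av{\Psi'}$ vary by at most $Cr(\overline a+\overline{\sigma_1})$. This gives (\ref{eq:C}).

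\subsection*{The first returns form an abelian lattice}

We identify a discrete subgroup of $V$, which need not have full rank, with its counting measure. Let $\zeta_0$ be a smooth function of $\Theta$ with values in $[0,1]$, equal to $1$ for $\Theta\leq5/4$ and to $0$ for $\Theta\geq3/2$. It is admissible.

\begin{prop} Let $u_i\in F_i$ and $0<\rho_i\leq1$. Suppose that
$$ c(u_i)\to c,\qquad(\sigma_1+\sigma_2)(u_i,\rho_i)\to0,\qquad\av{\zeta_0}(u_i,\rho_i)\to\tau\in(0,1). $$
Then, after passing to a subsequence, there is a non-zero discrete subgroup $\Gamma\subset V$, abelian for $c$, such that
$$ \av\Psi(u_i,s\rho_i)\to\Psi(s^{-1}\Gamma) $$
for every $s>0$ and every admissible $\Psi$.
\end{prop}

Write $\nu_{i,X}=\nu(u_i,X,\rho_i)$. We pass to subsequences freely. By Lemma 2 and the Poincar\'e inequality, for each admissible $\Psi$ the functions $\widehat\Psi(u_i,\cdot,\rho_i)$ converge to a constant, locally in $L^1$ and almost everywhere on $V$. We may also assume that $w\to1$ almost everywhere. For $\Psi=\zeta_0$ the constant is $\tau$. So for almost every $X$ we have $5/4<\Theta<3/2$ when $i$ is large.

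Let $\zeta_1$ be a smooth function of $\Theta$, equal to $1$ for $\Theta\leq2$ and to $0$ for $\Theta\geq3$. We apply the previous paragraph to
\begin{equation}\label{eq:test} \Psi=\zeta_1\,\nu(\varphi), \end{equation}
where $\varphi$ is $\phi$ or belongs to a countable dense set of compactly supported smooth functions. We find that for almost every $X$ the measures $\nu_{i,X}$ converge vaguely to a limit $\nu_\infty$ which does not depend on $X$, and that $\Theta$ converges to a constant.

No mass is lost at infinity. To see this, apply (\ref{eq:exchange}) with $b=\phi\,1_{\{|X'|>R-1\}}$. It shows that the contribution to $\Theta$ of the atoms outside $B_R$ has integral at most $C/R$ with respect to $w1_{\{\Theta\leq2\}}dX$ on $B_1$, with $C$ independent of $R\geq 2$. By Fatou's lemma the limit of $\Theta$ is $\nu_\infty(\phi)$. Hence
$$5/4\leq\nu_\infty(\phi)\leq3/2,$$
and for almost every $X$ we have $\nu_{i,X}(\varphi)\to\nu_\infty(\varphi)$ for all $\varphi\in\cS$. By definition $\nu(u_i,X,s\rho_i)$ is the image of $\nu_{i,sX}$ under $\gamma\mapsto\gamma/s$. So the convergence stated in the proposition holds with $\nu_\infty$ in place of $\Gamma$. It remains to identify $\nu_\infty$.

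Apply (\ref{eq:exchange}) with $b=\phi\,(1-w)$, whose integral tends to zero. It shows that for almost every $X\in B_1$ the weights of the partners in any bounded set tend to $1$. Thus $\nu_\infty$ is a locally finite sum of point masses with positive integer multiplicities, and one of them is at $0$.

Let $\gamma$ be an atom of $\nu_\infty$ and fix $R>|\gamma|+2$. There are sets $U_i\subset B_R$, with measure tending to zero, such that on $B_R\setminus U_i$ we have $w\geq1/2$ and $\Theta\leq2$, and such that $\nu_{i,X}\to\nu_\infty$ and $\sigma+\overline{\sigma_1}\to0$ uniformly there. By (\ref{eq:exchange}) with $b=1_{U_i}$, for large $i$ there is a point $X_i\in B_1\setminus U_i$ which has no partner in $U_i$. Since $\nu_{i,X_i}\to\nu_\infty$, it has a partner $X_i'$ with $X_i'-X_i\to\gamma$.

The measure $\nu_{i,X_i'}$ is the translate of $\nu_{i,X_i}$ by $X_i-X_i'$, and it also converges to $\nu_\infty$. So $\nu_\infty$ is invariant under translation by $-\gamma$. It follows that the atoms form a discrete subgroup $\Gamma$ and all have the same multiplicity. The bounds on $\nu_\infty(\phi)$ show that this multiplicity is one and that $\Gamma\neq0$.

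Finally, the flow lines defined by $X_i$ and $X_i'$ have the same end points. We apply (\ref{eq:C}) to both and subtract. This gives
$$\av{D_{\alpha_{X_i'-X_i}}\Psi}(u_i,\rho_i)\to0,$$
so $D_{\alpha_\gamma}\Psi(\Gamma)=0$ for every admissible $\Psi$. For the functions (\ref{eq:test}) this says that
$$ \sum_{\gamma'\in\Gamma}d\varphi_{\gamma'}\big([\gamma',\gamma]_c\big)=0. $$
Taking $\varphi$ to be supported near a single $\gamma'$, we get $[\gamma',\gamma]_c=0$. This proves Proposition 2.

\subsection*{The vector field}

At most scales a lattice looks like a linear subspace. We use this to transfer the map $f$ from subspaces to measures.

\begin{prop} Assume (\ref{eq:hyp}) and let $\eta>0$. There are admissible functions $\Psi_1,\dots,\Psi_N$ and an admissible non-increasing function $\zeta$ of $\Theta$, equal to $1$ for $\Theta\leq2$, such that
$$ G(c,\nu)=\sum_jD_{\alpha_{Z_j}}\Psi_j(\nu) $$
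has the following properties.
\begin{itemize}
\item $|G|\leq C|c|\,|S\zeta|$ for all $c$ and $\nu$.
\item If $c\in\cC_0$ and $\Gamma$ is a discrete subgroup which is abelian for $c$, then
$$ \int_0^\infty\Big(G-(1-h(c))|S\zeta|\Big)_-\frac{ds}s\leq\eta(1+|c|^2), $$
where the integrand is evaluated at $\nu=s^{-1}\Gamma$ and the subscript denotes the negative part.
\end{itemize}
\end{prop}

Define a symmetric matrix and its trace by
$$ \Pi(\nu)=-\nu(\gamma\otimes\nabla\phi)/\nu(\phi),\qquad k(\nu)={\rm Tr}\,\Pi(\nu). $$
Then $\Pi$ is bounded and non-negative, $S\log\Theta=k$, and $|D_\alpha\log\Theta|\leq\|\alpha\|k$. If $\nu$ is a Lebesgue measure on a subspace $\fg$, integration by parts shows that $\Pi(\nu)$ is the orthogonal projection onto $\fg$. We regard $\Gr$ as the set of non-zero orthogonal projections, and extend $f$ to a smooth map on all symmetric matrices which vanishes near $0$. Put
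$$ G_0(c,\nu)=\sum_jD_{\alpha_{Z_j}}\big(f_j(\Pi)\big)(\nu). $$
An invertible linear map carries a Lebesgue measure on $\fg$ to a Lebesgue measure on its image. So for these measures $G_0=\Div f(c,\fg)$ and $k=\dim\fg$.

Fix a smooth function $z$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $z'<0$ on $(1,2)$. Let $\eta'>0$ be small. Choose a smooth $\chi$ with compact support in $(1,2)$ such that $0\leq\chi\leq|z'|$ and $\int(|z'|-\chi)\leq\eta'$. For a large number $L$, put $t=L^{-1}\log\Theta$ and define
$$ \zeta=z(t),\qquad\Psi_j=L^{-1}\chi(t)f_j(\Pi). $$
These functions are admissible, and
$$ |S\zeta|=L^{-1}|z'(t)|k,\qquad|G-L^{-1}\chi(t)G_0|\leq CL^{-2}|\chi'(t)|\,|c|\,k. $$
On the support of the $\Psi_j$ both $k$ and $|z'(t)|$ are bounded below. This gives the first property.

For the second, let $m_1\leq m_2\leq\dots$ be the successive minima of $\Gamma$, and let $\fg_s$ be the span of the elements of $\Gamma$ of length at most $s$. It is abelian for $c$. Given a large $K$, call $s$ {\it exceptional} if it lies in one of the intervals $[m_j/K,Km_j]$. The exceptional values have measure at most $2N\log K$ with respect to $ds/s$.

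Suppose that $s$ is not exceptional and let $\nu=s^{-1}\Gamma$. The lattice $s^{-1}\Gamma\cap\fg_s$ has a fundamental domain in $\fg_s$ of diameter at most $N/K$. So its contribution to $\nu(\varphi)$, for $\varphi\in\cS$, is a multiple of a fine Riemann sum. The other points of $s^{-1}\Gamma$ have length at least $K$. A set of diameter at most one contains no more points of a discrete subgroup than the closed unit ball does, so these other points contribute at most $C\Theta/K$. Hence as $K\to\infty$ the ratio $\nu(\varphi)/\Theta$ approaches its value for Lebesgue measure on $\fg_s$, uniformly in $\Gamma$ and in non-exceptional $s$.

Both $k$ and $G_0$ are continuous functions of finitely many such ratios, and $G_0$ is linear in $c$. We can therefore fix $K$, depending on $\eta'$ but not on $L$, so that the following holds at every non-exceptional $s$. If $\fg_s=0$ then $\Theta\leq2$, and the integrand in the proposition vanishes. If $\fg_s\neq0$ then $k\geq1/2$ and, by (\ref{eq:hyp}),
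$$ G_0-(1-h)k\geq-\eta'(1+|c|^2)k. $$
At exceptional $s$ we use only the bound $|G_0-(1-h)k|\leq C(1+|c|^2)$. Along the family $s^{-1}\Gamma$ we have $dt=L^{-1}k\,ds/s$. So the integral in the proposition is at most
$$ C(1+|c|^2)\Big(\eta'+\frac{\log K}L+\frac1L\int|\chi'|\Big), $$
with $C$ independent of $\eta'$, $\chi$, $K$ and $L$. We take $\eta'$ small and then $L$ large. This proves Proposition 3.

\subsection*{Integration over the scales}

Fix $\eta>0$, and take $\Psi_j$, $\zeta$ and $G$ from Proposition 3. Note that $|S\zeta|=-S\zeta$ is admissible. Choose $r_i\to0$ so slowly that $\delta_i/r_i^N\to0$. On $F_i$ we define
$$ I_i(u)=\int_0^{r_i}\av{G(c(u),\cdot)}\,\frac{dr}r,\qquad\theta_i(u)=\int_0^{r_i}\av{|S\zeta|}\,\frac{dr}r, $$
$$ \cE_i(u)=\sum_{l\geq0}\Big(\int_{2^{-l-1}r_i}^{2^{-l}r_i}(\sigma_1+\sigma_2)\,\frac{dr}r\Big)^{1/2}. $$
By (\ref{eq:small}) the norm of $\cE_i$ in $L^2(\mu_i)$ is at most $Cr_i^{1/2}$.

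For $0<r'<r''\leq r_i$ we have
\begin{equation}\label{eq:mono} \Big|\int_{r'}^{r''}\av{|S\zeta|}\,\frac{dr}r-\av\zeta(u,r')+\av\zeta(u,r'')\Big|\leq C\cE_i(u). \end{equation}
Indeed, if $r'$ and $r''$ lie in one of the dyadic intervals then the left hand side is bounded both by a constant and, from (\ref{eq:B}), by $C\int\sigma_1\,dr/r$. So it is bounded by the geometric mean of the two. The general case follows by addition.

Since $\av\zeta\to1$ as $r\to0$, we get from (\ref{eq:mono}) and (\ref{eq:thin}) that
\begin{equation}\label{eq:theta} 1_{T_i}-C\cE_i-C\delta_i/r_i^N\leq\theta_i\leq1+C\cE_i. \end{equation}
The first property in Proposition 3 gives
\begin{equation}\label{eq:dom} |I_i|\leq\int_0^{r_i}|\av G|\,\frac{dr}r\leq C|c|\,\theta_i\leq C|c|(1+\cE_i). \end{equation}
For each $r$, the bounded function $\av{\Psi_j}$ has integrable derivative by (\ref{eq:A}). The flow of $Z_j^*$ preserves $\mu_i$, so $\int Z_j^*\av{\Psi_j}\,d\mu_i=0$. By (\ref{eq:A}) and (\ref{eq:small}) it follows that $|\int\av G\,d\mu_i|\leq Cr$, and hence
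\begin{equation}\label{eq:stokes} \int_{F_i}I_i\,d\mu_i\to0. \end{equation}

We claim that if $u_i\in F_i$ satisfy $\cE_i(u_i)\to0$ and $c(u_i)\to c$, along any subsequence, then
\begin{equation}\label{eq:claim} \liminf\Big(I_i(u_i)-(1-h(c))\theta_i(u_i)\Big)\geq-\eta(1+|c|^2). \end{equation}
We may assume that the lower limit is a limit and that $\av{\zeta_0}(u_i,r_i)$ converges. Suppose first that it converges to $1$. Since $\zeta\geq\zeta_0$, (\ref{eq:mono}) gives $\theta_i(u_i)\to0$. Then $I_i(u_i)\to0$ by (\ref{eq:dom}), and (\ref{eq:claim}) holds.

Otherwise, choose $\tau$ strictly between the limit and $1$. Since $\av{\zeta_0}\to1$ as $r\to0$, for large $i$ there is a scale $\rho_i'<r_i$ with $\av{\zeta_0}(u_i,\rho_i')=\tau$. Write $e_i=\cE_i(u_i)$, which is positive. The integral of $\sigma_1+\sigma_2$ over $(0,r_i)$ with respect to $dr/r$ is at most $e_i^2$. So there is a scale $\rho_i$ between $\exp(-e_i)\rho_i'$ and $\rho_i'$ at which $\sigma_1+\sigma_2\leq e_i$. By (\ref{eq:B}) we still have $\av{\zeta_0}(u_i,\rho_i)\to\tau$. Thus Proposition 2 applies and gives a subgroup $\Gamma$.

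As $\Gamma\neq0$, the value of $\Theta$ on $s^{-1}\Gamma$ increases from $1$ to $\infty$ with $s$. Choose $s_1<1<s_2$ so that $\zeta(s_1^{-1}\Gamma)=1$ and $\zeta(s_2^{-1}\Gamma)=0$. By Proposition 2 and (\ref{eq:mono}), the contribution to $\theta_i(u_i)$ of the scales outside $[s_1\rho_i,s_2\rho_i]$ tends to zero. The same then holds for $I_i(u_i)$, since $|G|\leq C|c||S\zeta|$. We may assume that $r_i/\rho_i\to s_0\in[1,\infty]$. By bounded convergence, the left hand side of (\ref{eq:claim}) is
$$ \int_{s_1}^{\min(s_0,s_2)}\Big(G-(1-h(c))|S\zeta|\Big)(s^{-1}\Gamma)\,\frac{ds}s. $$
The second property in Proposition 3 now gives (\ref{eq:claim}).

To finish, consider the functions
$$ H_i=I_i-1_{T_i}+h(c)+\eta(1+|c|^2) $$
on $F_i$. By (\ref{eq:theta}) and (\ref{eq:claim}), we have $\liminf H_i(u_i)\geq0$ whenever $\cE_i(u_i)\to0$ and $c(u_i)$ is bounded. Since $\cE_i\to0$ in $L^2$ and $c$ is bounded in $L^2$, the negative part of $H_i$ tends to zero in measure. By (\ref{eq:dom}) this negative part is at most $1+C|c|+C|c|\cE_i$. Here $1+C|c|$ is bounded in $L^2$ and the last term tends to zero in $L^1$. So the negative part tends to zero in $L^1$. Together with (\ref{eq:stokes}) this gives
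$$ \limsup\Big(\mu_i(T_i)-\int h(c)\,d\mu_i\Big)\leq\eta(1+\Lambda). $$
Since $\eta$ was arbitrary, Theorem 3 is proved.

\section{Discussion}
\begin{enumerate}
\item The sign of the Einstein constant is essential: flat tori and lens spaces collapse everywhere with bounded curvature. Some thin part must also be allowed, as is shown by hyperbolic cusps and their Dehn fillings.

\item The Einstein equation enters only through the sign of the Ricci curvature and the estimate (\ref{eq:grad}). We never determine what happens where the curvature is large. In particular the quotient singularities studied in \cite{CD2} may occur, and we do not assume that the short loops are homotopically non-trivial. What matters is that the flow lines which have to be discarded at scale $r$ cause an error of order $r$ in (\ref{eq:small}), and this is summable over all dyadic scales. Working at the scale of the first returns is what allows us to use abelian subspaces, in place of the nilpotent algebras of \cite{CFG}.

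\item There are two things which we do not prove. First, our argument is by compactness and gives no explicit dependence of $\delta$ on $\epsilon$, whereas the four-dimensional estimate in \cite{CT} is explicit. Second, the lower volume bound in Corollary 2 depends on the ratio $E(M)/\Vol(M)$. We do not know whether a closed Einstein manifold with $\Ric=-g$ has volume bounded below in terms of its dimension alone. Theorem 1 shows that along any sequence with volume tending to zero the average of $|\Riem|^2$ must tend to infinity.
\end{enumerate}

\end{document}
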